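\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\title{Geodesic flow, left-handedness, and quarter-pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ann}{\mathbb A}
\newcommand{\un}{T^1}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\cro}{\mathrm{cr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\GF}[1]{\Phi_{#1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
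\newtheorem{ques}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
We prove that the geodesic flow of every closed oriented $2$-orbifold whose curvature satisfies $0<K_{\max}\le 4K_{\min}$ is left-handed, and that so is its lift to the $3$-sphere. The constant~$4$ is optimal. For the $2$-sphere this settles a conjecture of Florio and Hryniewicz, and the upper curvature bound can be replaced by a lower bound on the injectivity radius. It follows that every finite collection of closed geodesics on such an orbifold lifts to the boundary of a Birkhoff section.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the linking of the orbits of the geodesic flow~$\GF\Sigma$ on the unit tangent bundle~$\un\Sigma$ of a Riemannian $2$-orbifold~$\Sigma$. Following Ghys~\cite{Ghys}, a flow on a rational homology sphere is \emph{left-handed} if any two of its invariant measures link negatively. The geodesic flow of the round sphere is the basic example, and Ghys asked which other geodesic flows have this property.

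In negative curvature the answer is known. Dehornoy~\cite{D15} proved left-handedness for the orbifolds of types $(2,q,\infty)$ and $(2,3,4g{+}2)$. He then showed~\cite{D17} that a closed hyperbolic orbifold has a left-handed geodesic flow if and only if it is a sphere with three cone points. In that setting the choice of a negatively curved metric plays no role.

In positive curvature the metric does matter. It was conjectured in~\cite{D15} that all positively curved spheres have left-handed geodesic flows, but long ellipsoids are counter-examples~\cite{DR}. Say that a positively curved metric is \emph{$\delta$-pinched} if $K_{\min}\ge\delta K_{\max}$. Florio and Hryniewicz~\cite{FH} proved that the geodesic flow of a $0.7225$-pinched sphere lifts to a left-handed flow on~$\Sph^3$ (right-handed, with their orientation), and they raised

\begin{ques}\label{Q:Pinch}
What is the infimum of the numbers~$\delta$ such that the geodesic flow of every $\delta$-pinched sphere lifts to a left-handed flow on~$\Sph^3$?
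\end{ques}

They conjectured that the threshold is~$1/4$, as reported by Dehornoy and Rechtman~\cite{DR}. The latter proved left-handedness for strictly $1/4$-pinched spheres of revolution, whose flows are integrable, and showed that no smaller constant works. We prove the conjecture. Our statement includes the value $1/4$ itself, and it covers all orbifolds, including those that are not quotients of a surface.

\begin{theoA}
Let $\Sigma$ be a closed oriented Riemannian $2$-orbifold with $0<K_{\max}\le 4K_{\min}$. Then

\noindent$(i)$ the lift of $\GF\Sigma$ to the universal cover~$\Sph^3$ of~$\un\Sigma$ is left-handed,

\noindent$(ii)$ the flow $\GF\Sigma$ is left-handed; in particular any two distinct periodic orbits have a negative linking number.
\end{theoA}

On the sphere, no upper bound on the curvature is needed. By Klingenberg's theorem~\cite{Kl}, a sphere with $0<K\le1$ has injectivity radius at least~$\pi$, so the next statement contains the case of Theorem~A in which $\Sigma$ is covered by~$\Sph^2$.

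\begin{theoB}
The conclusions of Theorem~A hold for every oriented quotient~$\Sigma$ of a Riemannian $2$-sphere satisfying $K\ge 1/4$ and $\mathrm{inj}\ge\pi$.
\end{theoB}

The constants in both theorems are sharp. For the following result, which is due to Dehornoy and Rechtman, we include a short proof.

\begin{prop}[\cite{DR}]\label{P:Sharp}
For every $\delta<1/4$ there is a sphere with $\delta\le K\le 1$ on which neither the geodesic flow nor its lift to~$\Sph^3$ is left-handed.
\end{prop}

So the answer to Question~\ref{Q:Pinch} is~$1/4$. The statement in~\cite{DR} also lists $\delta=1/4$ among the values admitting a counter-example. For smooth metrics this value has to be removed, see Remark~\ref{R:End}.

A positively curved closed oriented orbifold is a sphere with at most three cone points. Hence Theorem~A and the theorem of~\cite{D17}, which provides the negatively curved case, together answer Ghys' question for quarter-pinched curvature of either sign.

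\begin{coro}
Let $\Sigma$ be a closed oriented $2$-orbifold whose curvature does not vanish and satisfies $\max|K|\le4\min|K|$. Then $\GF\Sigma$ is left-handed if and only if $\Sigma$ is a sphere with at most three cone points.
\end{coro}

Ghys' theorem on the sections of left-handed flows~\cite{Ghys} (see also~\cite[Theorem~1.1]{FH}) now gives

\begin{coro}
Let $\Sigma$ be as in Theorem~A or~B. Every non-empty finite collection of periodic orbits of~$\GF\Sigma$ bounds a Birkhoff section, possibly with multiplicities. Every non-empty finite collection of periodic orbits of the lift to~$\Sph^3$ is a fibered link.
\end{coro}

Here is an outline of the proof. As in~\cite{FH}, we work with the return map~$P$ on Birkhoff's annulus over a simple closed geodesic, and we use Florio's theorem~\cite{Fl} to pass from the rotation of tangent vectors to the rotation of pairs of points. In suitable coordinates on the plane covering the annulus, $P$ moves every point to the right by an amount between $0$ and~$1$, and it turns every vector by more than~$-\pi$. These two facts are all that we use about the metric.

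Each point of the annulus then determines an arc of the circle, namely its horizontal displacement. A pair of points can make a crossing of the wrong sign only if their arcs are nested, and it makes at most one. The first main step is a sharp bound on the probability that two arcs are nested (Lemma~\ref{L:Arcs}). This bound is exactly what is needed for the linking number to be non-positive. The second main step excludes the case of equality. In that case the two measures live above two disjoint arcs of the circle, and a shooting argument shows that the slope of a certain segment joining them would have to increase forever (Proposition~\ref{P:Annulus}).

Several tools are borrowed. The shooting argument is modelled on the method of sub- and supersolutions, as used for twist maps by Angenent~\cite{An}. Since $P$ need not be a twist map, we first build an isotopy from vector fields, in the manner of Smale~\cite{Sm}. Lemma~\ref{L:Displacement} is close to the result of Abbondandolo, Bramham, Hryniewicz and Salom\~ao~\cite{ABHS} that, for strictly $1/4$-pinched spheres, the geodesic arcs crossing a hemisphere are embedded. Our proof of that lemma is different and covers the limit case.

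Section~\ref{S:Def} contains the definitions. We study nested arcs in Section~\ref{S:Arcs} and maps of the annulus in Section~\ref{S:Annulus}. The return map is analysed in Section~\ref{S:Return}, and Theorems~A and~B are proved in Section~\ref{S:Link}. Section~\ref{S:Further} deals with sharpness and with two open questions.

\section{Definitions}\label{S:Def}

\subsection{Left-handed flows}

Orbifolds are connected, their singular points are cone points, and metrics are smooth. As in~\cite{D15,DR}, the manifold $\un\Sigma$ is oriented by the base followed by the fiber, and $\lk$ denotes the linking number for this orientation, or for its lift to a cover.

Let $\varphi$ be a non-singular flow on an oriented rational homology sphere. If $\varphi^T(y)$ is close to~$y$, we denote by $k(y,T)$ the arc $\varphi^{[0,T]}(y)$ closed by a segment that is straight in a fixed flow box at~$y$. When two such curves meet, the segments are perturbed in the $C^1$ topology.

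\begin{defi}\label{D:Left}
The flow $\varphi$ is \emph{left-handed} if the following two conditions hold.

\noindent$(a)$ For any two ergodic probability measures that are not carried by one and the same periodic orbit, and for almost every pair $(y,y')$ with respect to their product, the upper limit of
$\lk(k(y,T),k(y',T'))/TT'$, as $T,T'\to\infty$ with $\varphi^T(y)\to y$ and $\varphi^{T'}(y')\to y'$, is negative.

\noindent$(b)$ Along every periodic orbit, the rotation number of the linearized flow with respect to a Seifert framing is negative.
\end{defi}

Up to the orientation, this is the form given to Ghys' definition in~\cite[\S2.2]{FH}.

\subsection{Rotation of pairs of points}

We write $z=(x,w)$ for the points of~$\R^2$, we call $x(z)$ the abscissa, and $z+m$ stands for $z+(m,0)$. A diffeomorphism $F$ of~$\R^2$ is \emph{bounded} if it preserves the orientation and $F-\mathrm{id}$ is a bounded map. In this case the angle from $z'-z$ to $Fz'-Fz$ has a unique continuous determination $\omega_F(z,z')\in\R$ that tends to~$0$ as $|z'-z|\to\infty$. It extends continuously to infinitesimal pairs: $\omega_F(z;u)$ is a determination of the angle from the vector~$u$ to $D_zF(u)$. These angles add under composition.

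\begin{theo}[Florio~\cite{Fl}]\label{T:Florio}
For $z\ne z'$, there is a point $y$ of the segment $[z,z']$ such that $\omega_F(z,z')=\omega_F(y;z'-z)$.
\end{theo}

Florio uses the determination given by an isotopy from the identity to~$F$. It differs from ours by a constant, which does not affect the statement.

\section{Nested arcs on the circle}\label{S:Arcs}

A \emph{walk} consists of an ergodic probability-preserving map $P$ of a space $(\Omega,\mu)$, and of measurable maps $x:\Omega\to\R/\Z$ and $D:\Omega\to(0,1)$ such that $x\circ P=x+D$. With $z\in\Omega$ we associate the arc $I(z)=(x(z),x(z)+D(z)]$. The \emph{speed} of the walk is $A=\int D\,d\mu$. Writing $\{\cdot\}$ for the fractional part, we have $\one[y\in I]=D+\{x-y\}-\{x\circ P-y\}$, so that
\begin{equation}\label{E:Flux}
\mu(y\in I)=A\qquad\text{for every }y\in\R/\Z .
\end{equation}
Two arcs are \emph{nested} if one of them contains the other.

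\begin{lemma}\label{L:Arcs}
Consider two walks, the second one being denoted with primes. Assume that $x(z)\ne x'(z')$ for $\mu\times\mu'$-almost every $(z,z')$. Then
\[
(\mu\times\mu')(I\text{ and }I'\text{ are nested})\le A(1-A')+A'(1-A).
\]
If equality holds, then the circle is the disjoint union of two intervals $\Gamma,\Gamma'$ such that $x\in\Gamma$ and $x'\in\Gamma'$ almost surely.
\end{lemma}

\begin{proof}
Let $s,e$ be the origin and the end of~$I$, and $s',e'$ those of~$I'$. By invariance, these four points are almost surely distinct. So the two arcs are in one of four positions: they are \emph{disjoint}, or \emph{covering} (their complements are disjoint), or nested, or \emph{overlapping} (each contains exactly one endpoint of the other).

Rank the arcs of both walks together by length, breaking ties with an independent uniform label. Choose a threshold, and call the arcs above it \emph{long} and the others \emph{short}. Let $r$ and $r'$ be the probabilities that $I$ and $I'$ are long. As the threshold varies, $(r,r')$ describes a continuous monotone path from $(0,0)$ to~$(1,1)$. Define
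\[
\phi(I,I')=\begin{cases}\one[e\in I']&\text{if $I$ is long,}\\ \one[s\notin I']&\text{if $I$ is short,}\end{cases}
\]
and let $\Psi=\phi(I,I')+\phi(I',I)-\one[I\text{ and }I'\text{ are both long or both short}]$. A long arc is never contained in a short one, so the values of $\Psi$ are as follows.
\[
\begin{array}{l|cccc}
&\text{disjoint}&\text{covering}&\text{overlapping}&\text{nested}\\\hline
\text{both long}&-1&1&0&0\\
\text{both short}&1&-1&0&0\\
\text{one of each}&1&1&1&0
\end{array}
\]
Thus $\Psi\le\one[\text{not nested}]$. By~\eqref{E:Flux}, the mean of~$\Psi$ is
\begin{multline*}
rA'+(1-r)(1-A')+r'A+(1-r')(1-A)-rr'-(1-r)(1-r')\\
=AA'+(1-A)(1-A')-2(r-A)(r'-A').
\end{multline*}
Choosing the threshold so that $r=A$ gives the inequality.

Suppose that equality holds. If the path avoided the point $(A,A')$, it would contain a point with $(r-A)(r'-A')<0$, and the inequality would be strict. So we can take $r=A$ and $r'=A'$. By the table, almost surely, two long arcs $I,I'$ are covering or nested, and two short arcs $I,I'$ are disjoint or nested. Set
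\[
f'(y)=\mu'(I'\text{ is short and }y\in I')=\mu'(I'\text{ is long and }y\notin I'),
\]
the two expressions being equal by~\eqref{E:Flux} and $r'=A'$. We get $f'(s)=f'(e)$ almost surely, from the first expression if $I$ is short and from the second if $I$ is long. By ergodicity, $f'\circ x$ is almost surely a constant~$b'$. Moreover, for almost every short~$I$, the short arcs $I'$ containing~$I$ have mass~$b'$. Define $b$ symmetrically. If $b$ and $b'$ were both positive, almost every short arc would be outranked by a set of short arcs of mass at least $\min(b,b')$. This fails for the short arcs of highest rank. So we may assume $b'=0$.

Let $\nu=x_*\mu$. The equality $b'=0$ says that, almost surely, $\nu(I')=0$ if $I'$ is short and $\nu(I')=1$ if $I'$ is long. Hence the function $z'\mapsto\nu((0,x'(z')])\bmod1$ is invariant, and therefore constant. Also $x'$ is almost surely not an atom of~$\nu$. Fix a typical value $y_0$ of~$x'$, and let $\Gamma'$ be the union of the closed arcs of $\nu$-measure zero that contain~$y_0$. This is an interval of $\nu$-measure zero which contains $x'$ almost surely. We take for $\Gamma$ its complement.
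\end{proof}

\section{Crossings for maps of the annulus}\label{S:Annulus}

\subsection{Admissible maps}

Let $\Ann=\R/\Z\times\R$.

\begin{defi}\label{D:Adm}
A bounded diffeomorphism $P$ of~$\R^2$ commuting with $z\mapsto z+1$ is \emph{admissible} if there are $\eps,\eta>0$ such that, for every point $z$ and every direction~$u$,
\[
\eps\le x(Pz)-x(z)\le1-\eps\qquad\text{and}\qquad\omega_P(z;u)\ge-\pi+\eta .
\]
\end{defi}

In this section $P$ is admissible. By Theorem~\ref{T:Florio} we have $\omega_P(z,z')\ge-\pi+\eta$ for all pairs. Every ergodic invariant probability measure on~$\Ann$ defines a walk, with $D(z)=x(Pz)-x(z)$.

Let $z,z'$ be points of~$\R^2$ with $x(z)<x(z')$ and $x(Pz)\ne x(Pz')$. We always take the argument of a vector pointing to the right in $(-\frac\pi2,\frac\pi2)$. The \emph{crossing number} $\kappa(z,z')=\kappa(z',z)$ is the integer such that
\[
\arg(z'-z)+\omega_P(z,z')\in\left(-\tfrac\pi2,\tfrac\pi2\right)+\kappa(z,z')\,\pi .
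\]
It is at least $-1$, and it is odd exactly when $P$ reverses the order of the two abscissae. For points of~$\Ann$ we choose lifts and set $\bar\kappa(z,z')=\sum_{m\in\Z}\kappa(z,z'+m)$, which is a finite sum. The order is reversed for at most one~$m$, and such an~$m$ exists exactly when $I(z)$ and $I(z')$ are nested. Hence
\begin{equation}\label{E:Kappa}
\bar\kappa(z,z')\ge-\one[I(z)\text{ and }I(z')\text{ are nested}].
\end{equation}
The goal of this section is the following strict inequality.

\begin{prop}\label{P:Annulus}
Let $\mu,\mu'$ be ergodic $P$-invariant probability measures on~$\Ann$, with speeds $A,A'$, such that $x(z)\ne x(z')$ for $\mu\times\mu'$-almost every pair. Then
\[
(\mu\times\mu')(\bar\kappa<0)<A(1-A')+A'(1-A).
\]
\end{prop}

\subsection{A monotone isotopy}

Let $G=-P$ be the map~$P$ followed by a half-turn, and set $\omega_G=\omega_P+\pi$, so that $\omega_G\ge\eta$. We write $a\prec b$ if $x(a)<x(b)$ and $\kappa(a,b)=-1$. In this case $Gb-Ga$ points to the right, and
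\begin{equation}\label{E:Turn}
\arg(Gb-Ga)=\arg(b-a)+\omega_G(a,b)\ge\arg(b-a)+\eta .
\end{equation}
The next lemma interprets $\prec$ as the order between graphs of functions.

\begin{lemma}\label{L:Isotopy}
Let $Q$ be a bounded open rectangle with sides parallel to the axes. There is a smooth family of functions $\xi_\tau:\R^2\to\R$, $\tau\in[0,1]$, with $\xi_0=x$, such that for all distinct $a,b$ in~$G^{-1}(Q)$:

\noindent$(i)$ $\xi_1(b)-\xi_1(a)$ and $x(Gb)-x(Ga)$ have the same sign, or both vanish;

\noindent$(ii)$ the zeros of $\tau\mapsto\xi_\tau(b)-\xi_\tau(a)$ are simple, and if $\tau=1$ is a zero with negative derivative, then $Gb$ lies vertically above~$Ga$;

\noindent$(iii)$ $a\prec b$ if and only if $\xi_\tau(a)<\xi_\tau(b)$ for all~$\tau$.
\end{lemma}

\begin{proof}
Let $u_z$ be the unit vector that $D_zG$ sends to the upward vertical direction. Choose a smooth positive function~$\psi$ that equals $\omega_G(z;u_z)$ on $G^{-1}(Q)$, and equals~$\pi$ outside the open disc of some radius~$R$ about the origin. Let $V_\tau$ be the unit vector field with argument $\pi/2-\tau\psi$. Outside the disc it is a constant vector~$v_\tau$. By the Poincar\'e--Bendixson theorem no half-trajectory of~$V_\tau$ is bounded. Hence every trajectory meets the line $\langle z,v_\tau\rangle=-R$ exactly once.

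Let $\xi_\tau(z)$ be the coordinate of this intersection point for the trajectory of~$z$, measured in the direction obtained by turning~$v_\tau$ clockwise by~$\pi/2$. Let $\zeta_\tau(z)+R$ be the time from that point to~$z$. Then $G_\tau=(\xi_\tau,\zeta_\tau)$ is an isotopy of the plane, with $G_0=\mathrm{id}$, and $G_\tau$ sends $V_\tau$ to the upward vertical field.

On $G^{-1}(Q)$ we have $V_1(z)=u_z$. So, on~$Q$, the map $G_1\circ G^{-1}$ preserves the orientation and sends upward vertical segments to upward vertical segments. It follows that the vectors $G_1b-G_1a$ and $Gb-Ga$ point simultaneously to the right, to the left, straight up or straight down. This proves~$(i)$.

Differentiating $d\xi_\tau(V_\tau)=0$ with respect to~$\tau$ gives $d(\partial_\tau\xi_\tau)(V_\tau)=-\psi\,d\xi_\tau(V_\tau^\perp)<0$, where $V_\tau^\perp$ is $V_\tau$ turned clockwise by~$\pi/2$. So $\partial_\tau\xi_\tau$ has a negative derivative along the trajectories of~$V_\tau$. Therefore the vector $G_\tau b-G_\tau a$ passes through the vertical directions only transversally and counterclockwise. This proves~$(ii)$.

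Finally, compare $\omega_G(a,b)$ with the total rotation of $G_\tau b-G_\tau a$ for $\tau\in[0,1]$. The vectors $G_1b-G_1a$ and $Gb-Ga$ are never opposite. On the infinitesimal pair $(z;u_z)$, both rotations are equal to $\psi(z)$. By connectedness they always differ by less than~$\pi$. Hence, if $x(a)<x(b)$ and $x(Ga)\neq x(Gb)$, the vector $G_\tau b-G_\tau a$ is vertical for exactly $\kappa(a,b)+1$ values of~$\tau$. This proves~$(iii)$.
\end{proof}

\begin{lemma}\label{L:Four}
Let $a_1,a_2,b_1,b_2$ be points with $a_i\prec b_j$ for all $i,j$. Assume that
\[
x(a_2)\le x(a_1),\quad x(b_1)\le x(b_2),\quad x(Ga_1)\le x(Ga_2),\quad x(Gb_2)\le x(Gb_1).
\]
Then $\arg(Gb_2-Ga_2)\ge\arg(b_1-a_1)+\eta$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:Isotopy} with a rectangle containing the images under~$G$ of $a_2$, $b_2$ and the segment $[a_1,b_1]$. Define two barriers
\[
h^-(\tau)=\max_i\xi_\tau(a_i),\qquad h^+(\tau)=\min_j\xi_\tau(b_j).
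\]
We have $h^-<h^+$ on $[0,1]$. The barriers are realized by $a_1,b_1$ at $\tau=0$, and by $a_2,b_2$ at $\tau=1$. For $t\in[0,1]$, let $z_t=(1-t)a_1+tb_1$ and $h_t(\tau)=\xi_\tau(z_t)$. If $t<1$, then $h_t(0)<h^+(0)$ and $z_t$ differs from $b_1,b_2$. So, by Lemma~\ref{L:Isotopy}$(ii)$, $h_t$ cannot meet $h^+$ at an interior time without crossing it. The same holds for $t>0$ and~$h^-$.

Let $T^-$ be the set of those~$t$ for which $h_t$ meets $h^-$ without having met~$h^+$ before, and define $T^+$ symmetrically. These sets are disjoint, with $0\in T^-$ and $1\in T^+$. They are closed. Indeed, if $t$ is a limit of points of~$T^-$, there is $\tau_0$ with $h_t(\tau_0)=h^-(\tau_0)$ and $h_t\le h^+$ on $[0,\tau_0]$. Then $t<1$, since $h_1\ge h^+$, and so $h_t<h^+$ on $[0,\tau_0]$ by the previous paragraph. The argument for $T^+$ is the same.

Let $t_+=\min T^+>0$ and $b=z_{t_+}$. The parameters slightly smaller than~$t_+$ belong to neither set, so their graphs stay between the barriers. Hence $h^-\le h_{t_+}\le h^+$. If $t_+=1$, this gives $h_{t_+}=h^+$. If $t_+<1$, the graph can meet $h^+$ only at $\tau=1$, and it does meet it. In both cases $\xi_\tau(b)\le\xi_\tau(b_2)$ for all~$\tau$, with equality at $\tau=1$. By Lemma~\ref{L:Isotopy}$(ii)$, the point $Gb$ is equal to $Gb_2$ or lies vertically below it. Moreover $h_{t_+}$ does not meet~$h^-$, so that $a_1\prec b$ and $a_2\prec b$.

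Now repeat the argument with both $b_1$ and $b_2$ replaced by~$b$, using $\max T^-$ instead of $\min T^+$. We obtain a point $a\in[a_1,b)$ with $a\prec b$, such that $Ga$ is equal to $Ga_2$ or lies vertically above it. Therefore $\arg(Gb_2-Ga_2)\ge\arg(Gb-Ga)$. Since $b-a$ is a positive multiple of $b_1-a_1$, the result follows from~\eqref{E:Turn}.
\end{proof}

\subsection{The case of equality}

\begin{proof}[Proof of Proposition~\ref{P:Annulus}]
The weak inequality follows from~\eqref{E:Kappa} and Lemma~\ref{L:Arcs}. Suppose that equality holds. Then equality holds in Lemma~\ref{L:Arcs}, and $\bar\kappa=-1$ for almost every nested pair. So almost every pair has the following property:

\smallskip
$(*)$ if $P$ reverses the order of the abscissae of two lifts, their crossing number is~$-1$.
\smallskip

\noindent The intervals $\Gamma,\Gamma'$ of Lemma~\ref{L:Arcs} lift to a partition of~$\R$ into consecutive intervals $\Gamma_j$, $j\in\Z$, with $\Gamma_{j+2}=\Gamma_j+1$. Let $x_j^-$ and $x_j^+$ be the essential infimum and supremum of the abscissa on~$\Gamma_j$, for the lift of $\mu$ or $\mu'$ according to the parity of~$j$. A typical point above~$\Gamma_j$ is sent above $\Gamma_j$ or~$\Gamma_{j+2}$. Since the displacement lies in $[\eps,1-\eps]$, a typical point $z$ above~$\Gamma_j$ satisfies:

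-- if $x(z)>x_j^+-\eps$, then $Pz$ is above $\Gamma_{j+2}$ and $P^{-1}z$ is above~$\Gamma_j$;

-- if $x(z)<x_j^-+\eps$, then $Pz$ is above $\Gamma_j$ and $P^{-1}z$ is above~$\Gamma_{j-2}$.

Fix an integer $N>\pi/\eta$. Take large finite random samples $Z$ for~$\mu$ and $Z'$ for~$\mu'$, and let $Z_n\subset\R^2$ be the set of lifts of $P^n(Z\cup Z')$. With positive probability, for all $0\le n\le N$, the points of~$Z_n$ are typical, all pairs in $P^nZ\times P^nZ'$ satisfy~$(*)$, and $Z_n$ has points above each~$\Gamma_j$ whose abscissae are at distance less than~$\eps$ from $x_j^-$ and from~$x_j^+$. Fix such samples. Let $r_n$ be a rightmost point of $Z_n$ above~$\Gamma_n$, and let $l_n$ be a leftmost point of~$Z_n$ above~$\Gamma_{n+1}$. For $n<N$, set
\[
a_1=r_n,\qquad b_1=l_n,\qquad a_2=P^{-1}l_{n+1},\qquad b_2=P^{-1}r_{n+1}.
\]
The points $a_i$ are above~$\Gamma_n$ and are sent above~$\Gamma_{n+2}$. The points $b_j$ are above~$\Gamma_{n+1}$ and are sent above~$\Gamma_{n+1}$. So $(*)$ gives $a_i\prec b_j$. The four inequalities required in Lemma~\ref{L:Four} hold because $r_n,l_n,r_{n+1},l_{n+1}$ are extremal. As $Gb_2-Ga_2=l_{n+1}-r_{n+1}$, that lemma gives
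\[
\arg(l_{n+1}-r_{n+1})\ge\arg(l_n-r_n)+\eta .
\]
All these arguments lie in $(-\frac\pi2,\frac\pi2)$, which contradicts $N\eta>\pi$.
\end{proof}

\section{The return map of a pinched orbifold}\label{S:Return}

\subsection{Hemispheres}

\begin{defi}\label{D:Hemi}
A \emph{hemisphere} is a closed disc~$H$, bounded by a simple closed geodesic in a positively curved Riemannian sphere, such that

\noindent(H1) $K\ge1/4$ on~$H$;

\noindent(H2) no geodesic arc in~$H$ of length less than~$\pi$ has conjugate endpoints;

\noindent(H3) two distinct geodesic arcs in~$H$ with the same endpoints have total length at least~$2\pi$.
\end{defi}

By (H3), geodesic loops in~$H$ have length at least~$2\pi$. In Theorem~A we rescale the metric so that $1/4\le K\le1$. In both theorems the orbifold is finitely covered by a sphere with two cone points of coprime orders $p,q\ge1$, where order~$1$ means a regular point. We denote this cover by~$\hat\Sigma$. In Theorem~B we have $p=q=1$.

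\begin{lemma}\label{L:Split}
There is a simple closed geodesic~$c$ in the regular part of~$\hat\Sigma$ that cuts it into two discs, which are the quotients of two hemispheres by rotation groups of orders $p$ and~$q$.
\end{lemma}

\begin{proof}
A simple closed geodesic with at most one singular point on each side exists by the Lusternik--Schnirelmann theorem (see~\cite{Gr}) if $p=q=1$, and by a theorem of Lange~\cite{La} otherwise.

On a sphere with $\mathrm{inj}\ge\pi$, condition (H2) is clear. If two geodesic arcs from $y$ to~$y'$ have total length less than~$2\pi$, they stay in the open ball of radius~$\pi$ about~$y$. So both are shorter than~$\pi$, and they coincide. This gives (H3), and settles the case of Theorem~B.

In the case of Theorem~A, each side of~$c$ is covered by a smooth disc~$H$ with geodesic boundary and $1/4\le K\le1$. So (H1) and (H2) hold. In Fermi coordinates along $\partial H$ the metric is $dr^2+f(r,s)^2ds^2$, with $\partial_rf(0,s)=0$. The double of~$H$ corresponds to $f(|r|,s)$, which agrees to second order along $r=0$ with a smooth extension of~$f$. Interpolating between the two in a thin collar of the second copy, we embed $H$ in a smooth sphere with $0<K\le1+\epsilon$, for any $\epsilon>0$. Klingenberg's bound $\mathrm{inj}\ge\pi/\sqrt{1+\epsilon}$ gives (H3) as $\epsilon\to0$.
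\end{proof}

\subsection{Chords}

Fix a hemisphere~$H$. Orient it, and parametrize its boundary by arc length $x\in\R/L\Z$. By a theorem of Birkhoff~\cite[Chapter~VI]{Bi}, every geodesic meeting the interior of~$H$ reaches $\partial H$ in both directions. For $\theta\in(0,\pi)$, the \emph{chord} $(x,\theta)$ is the geodesic that leaves the point~$x$ at angle~$\theta$ with the oriented boundary, up to its first return to~$\partial H$. Let $\ell$ be its length, and $\theta_1\in(0,\pi)$ its angle with the oriented boundary on arrival. These are smooth functions of $(x,\theta)$.

Let $\ell_\pm(x)\in[\pi,2\pi]$ be the distance from $x$ to its first conjugate point along~$\partial H$, forwards or backwards. As $\theta\to0$, the distance from the chord to the boundary is $\theta J+O(\theta^2)$ in the $C^1$ sense, where $J$ is the Jacobi field along $\partial H$ with $J(0)=0$ and $J'(0)=1$. Hence $\ell\to\ell_+(x)$ and $\theta_1/\theta\to|J'(\ell_+(x))|>0$, uniformly in~$x$. The situation is symmetric as $\theta\to\pi$. In particular $\ell$ extends continuously to the closed annulus $\R/L\Z\times[0,\pi]$.

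A non-zero solution of $J''+KJ=0$ gives a plane curve $(-J,2J')$, whose angular velocity is
\begin{equation}\label{E:Prufer}
\frac{2KJ^2+2J'^2}{J^2+4J'^2}\ge\frac12 .
\end{equation}
We call the total angle swept along a geodesic arc the \emph{advance} of~$J$. It is at least half the length of the arc, with equality only if $K\equiv1/4$ along the arc. The next two lemmas are variations on Klingenberg's arguments.

\begin{lemma}\label{L:Advance}
Every chord has length at least~$\pi$. Moreover there is $\eta>0$ such that the advance of every non-zero Jacobi field along every chord is at least $(\pi+\eta)/2$.
\end{lemma}

\begin{proof}
A chord that minimizes $\ell$ must contain a pair of conjugate points. Otherwise its endpoints could be moved independently along~$\partial H$, so it would be orthogonal to $\partial H$ at both ends. Since $K>0$ and $\partial H$ is geodesic, the second variation in the direction of a parallel normal field would be negative, and a nearby chord would be shorter. As $\ell_\pm\ge\pi$, condition (H2) now gives $\ell\ge\pi$.

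The advance is a continuous function of a point of the closed annulus and of the initial direction of $(-J,2J')$, and it is at least~$\pi/2$. Equality would require $\ell=\pi$ and $K\equiv1/4$ along the arc, so that the arc would contain no conjugate points. This is impossible on the boundary of the annulus by the definition of $\ell_\pm$, and in the interior by the first paragraph. We conclude by compactness.
\end{proof}

\begin{lemma}\label{L:Border}
$(i)$ No chord is a loop of length~$2\pi$ along which $K\equiv1/4$.

\noindent$(ii)$ We have $\ell_\pm(x)<L$ for every~$x$.
\end{lemma}

\begin{proof}
$(i)$ Cut such a loop at its midpoint. The two halves have length~$\pi$ and no conjugate points, and at the base point they make an angle less than~$\pi$. Moving the base point into~$H$ along the bisector deforms them into two shorter geodesic arcs of~$H$ with the same endpoints. This contradicts~(H3).

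$(ii)$ We have $\ell_\pm\le2\pi\le L$. If $\ell_\pm(x)=L$, then $L=2\pi$ and $K\equiv1/4$ along~$\partial H$. Cut $\partial H$ into two halves of length~$\pi$, and push their two common endpoints into~$H$ along the normal geodesics. On each half, the corresponding Jacobi field is $J(t)=\sqrt2\cos(t/2-\pi/4)$. It is positive, so the deformed geodesic arcs lie in~$H$. The first variation of their length vanishes, and the second is $[JJ']_0^\pi=-1$. Again this contradicts~(H3).
\end{proof}

\subsection{The map defined by a hemisphere}

We need a real-valued displacement of the endpoint of a chord. Identify $H$ with the Euclidean unit disc by a diffeomorphism sending $x$ to $e^{2\pi ix/L}$. For a chord, let $\Theta$ be the total Euclidean turning of its tangent, and let $\hat\theta,\hat\theta_1\in(0,\pi)$ be its Euclidean angles with the oriented boundary. Set
\[
D=\frac{L}{2\pi}\,(\Theta+\hat\theta+\hat\theta_1).
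\]
Then $D$ is continuous, and the chord ends at the point $x+D$. By the Umlaufsatz, $0<D<L$ whenever the chord is embedded. Also $D$ tends to $\ell_+(x)$ as $\theta\to0$, and to $L-\ell_-(x)$ as $\theta\to\pi$.

We replace $\theta$ by the coordinate $w=2\log\tan(\theta/2)$, and $\theta_1$ by the corresponding~$w_1$. Define
\[
F_H:\R^2\to\R^2,\qquad F_H(x,w)=(x+D,w_1).
\]
This is a diffeomorphism. The map $F_H-\mathrm{id}$ is bounded, because of the limits of $D$, $\theta_1/\theta$ and $(\pi-\theta_1)/(\pi-\theta)$. A tangent vector $u=(\delta x,\delta w)$, with image $(\delta x_1,\delta w_1)$, corresponds to the normal Jacobi field $J_u$ with $J_u(0)=-\sin\theta\,\delta x$ and $J_u'(0)=\delta\theta$. On arrival we have $J_u(\ell)=\sin\theta_1\,\delta x_1$ and $J_u'(\ell)=-\delta\theta_1$. Since $\delta w=2\delta\theta/\sin\theta$, this reads
\begin{equation}\label{E:Jacobi}
(-J_u,2J_u')(0)=\sin\theta\,(\delta x,\delta w),\qquad(-J_u,2J_u')(\ell)=-\sin\theta_1\,(\delta x_1,\delta w_1).
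\end{equation}
In particular $F_H$ preserves the orientation.

\begin{lemma}\label{L:Rotation}
The angle $\omega_{F_H}(z;u)$ is the advance of $J_u$ minus~$\pi$.
\end{lemma}

\begin{proof}
By~\eqref{E:Jacobi} the two quantities differ by a constant multiple of~$2\pi$. Consider a horizontal line on which $\theta$ is very small, and let $u$ be horizontal. Then $J_u'(0)=0$. By Sturm's separation theorem, $J_u$ has exactly one zero along the chord, and it is not at the end. So its advance lies in $(\pi/2,3\pi/2)$. On the other hand $\omega_{F_H}(z,z+kL)=0$ for large integers~$k$. By Theorem~\ref{T:Florio}, $\omega_{F_H}(\,\cdot\,;u)$ vanishes somewhere on the line. Hence the constant is zero.
\end{proof}

\begin{lemma}\label{L:Displacement}
The values of $D$ lie in a compact subset of $(0,L)$.
\end{lemma}

\begin{proof}
The function $D$ extends continuously to the closed annulus, and its boundary values lie in $(0,L)$ by Lemma~\ref{L:Border}$(ii)$. Suppose that $D\le0$ somewhere. On the vertical line through such a point, $D$ reaches its minimum at some point~$z_0$. For $z$ on this line, $F_Hz-F_Hz_0$ lies in the closed right half-plane. Since $\omega_{F_H}(z_0,z)$ tends to~$0$ at infinity, it lies in $[-\pi,0]$ for $z$ above~$z_0$, and in $[0,\pi]$ for $z$ below~$z_0$. Letting $z$ tend to~$z_0$, we get $\omega_{F_H}(z_0;u)=0$ for $u$ vertical.

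By Lemma~\ref{L:Rotation}, the advance of $J_u$ along the chord~$z_0$ is~$\pi$. So this chord has length at most~$2\pi$, with equality only if $K\equiv1/4$ along it. But it is not embedded, since $D(z_0)\le0$. Hence it contains a loop, whose length is at least~$2\pi$. This contradicts Lemma~\ref{L:Border}$(i)$. If $D\ge L$ somewhere, the same argument applies at a maximum.
\end{proof}

Return to the geodesic~$c$ of Lemma~\ref{L:Split}. Orient it, and let $L_c$ be its length. Let $H$ and~$H'$ be the hemispheres covering its left and right sides, both oriented so that their boundary orientation is that of~$c$. Their boundaries have lengths $pL_c$ and~$qL_c$, and both $F_H$ and $F_{H'}$ commute with the translation by~$L_c$. The unit vectors based on~$c$ and pointing to its left form Birkhoff's open annulus, and $F_{H'}\circ F_H$ is a lift of the first return map to this annulus. We divide both coordinates by $(p+q)L_c$ and call the resulting map~$P$. Lemmas~\ref{L:Advance}, \ref{L:Rotation} and~\ref{L:Displacement} give

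\begin{prop}\label{P:Adm}
The map $P$ is admissible. \qed
\end{prop}

\section{Linking numbers}\label{S:Link}

\subsection{A formula for closed braids}

Let $c_+$ and $c_-$ be the orbits of $\GF{\hat\Sigma}$ given by the two orientations of~$c$. They correspond to the ends $w\to-\infty$ and $w\to+\infty$ of the annulus. Their complement is the mapping torus of $P$ acting on $\R^2/\frac1{p+q}\Z$. Choose an isotopy $(P_t)$ from the identity to~$P$ that commutes with this group of translations. It identifies the mapping torus with the product of the annulus by a circle, the orbits being the curves $t\mapsto(P_tz,t)$. The total rotation of $P_tz'-P_tz$ is $\omega_P(z,z')$, since both vanish for $z'=z+k$ with $k$ a large integer.

The homology class of a closed curve in the complement of~$c_\pm$ is a pair $(n,X)$, where $n$ is the total variation of~$t$ and $X$ that of~$x$. Near $c_+$, the displacement $x(Pz)-x(z)$ is the rescaled distance travelled along~$c_+$ during one return. Near~$c_-$, it is $1$ minus the rescaled distance travelled along~$c_-$. So the meridians of $c_+$ and $c_-$ have classes $(1,0)$ and~$(1,1)$.

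Both meridians lift to closed curves in the cover $\Ann\times\R/\Z$. This cover therefore extends to an unbranched cover $M$ of $\un\hat\Sigma$. It is a union of two solid tori whose meridians meet once, so $M=\Sph^3$. We keep the notation $c_\pm$ for the cores of these tori.

If $y$ denotes the distance to the left of~$c$, the orientation of $\un\hat\Sigma$ along Birkhoff's annulus is $dx\wedge dy\wedge d\theta$. It is opposite to $dx\wedge dw\wedge dt$. So $\Lk=-\lk$ is the linking number for the orientation $dx\wedge dw\wedge dt$, and our task is to show that $\Lk$ is positive.

Let $\beta,\beta'$ be disjoint closed braids in $\Ann\times\R/\Z$. Consider the vectors that join, in a common level~$t$, a point of~$\beta$ to a lift of a point of~$\beta'$. We denote by $\cro(\beta,\beta')$ the algebraic number of their passages through a vertical direction, counted positively when counterclockwise.

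\begin{lemma}\label{L:Formula}
If $\beta$ and $\beta'$ have classes $(n,X)$ and $(n',X')$, then in~$M$ we have
\[
2\,\Lk(\beta,\beta')=\cro(\beta,\beta')+X(n'-X')+X'(n-X).
\]
Moreover $\Lk(c_+,\beta)=n-X$, $\Lk(c_-,\beta)=X$ and $\Lk(c_+,c_-)=1$.
\end{lemma}

\begin{proof}
The braid $\beta$ is homologous to $Xc_+$ in the complement of~$c_-$, and to $(n-X)c_-$ in the complement of~$c_+$. Let $\sigma=\Lk(c_+,c_-)$. A crossing change modifies $\Lk$ and $\frac12\cro$ by the same amount, so $\Lk-\frac12\cro$ is unchanged when $\beta'$ is translated vertically. When $\beta'$ is entirely above~$\beta$, we have $\Lk=\sigma X(n'-X')$ and $\cro=n'X-nX'$. When it is entirely below, we have $\Lk=\sigma X'(n-X)$ and $\cro=nX'-n'X$. Comparing the two values, for classes with $n'X\ne nX'$, gives $\sigma=1$. The formulas follow.
\end{proof}

We may change the coordinates by a shear $(x,w)\mapsto(x+\lambda w,w)$. For small~$\lambda$ the map $P$ remains admissible, and Lemma~\ref{L:Formula} still holds. Two distinct points of~$\Ann$ have the same sheared abscissa for at most countably many~$\lambda$. So, by Fubini's theorem, if two measures on~$\Ann$ have no common atom, we can arrange that $x(z)\ne x(z')$ for almost every pair.

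\subsection{Pairs of measures}

\begin{prop}\label{P:Measures}
The flow on~$M$ satisfies condition~$(a)$ of Definition~\ref{D:Left}.
\end{prop}

\begin{proof}
Suppose first that neither measure is carried by~$c_\pm$. The return time is bounded above and bounded away from zero. So the measures induce ergodic $P$-invariant probability measures $\mu,\mu'$ on~$\Ann$, with no common atom. After a shear, Proposition~\ref{P:Annulus} applies to them.

Consider two curves $k(y,T)$ and $k(y',T')$, making $n$ and $n'$ returns. Project each closing segment along the flow to the annulus, and straighten it. This takes place in a fixed flow box, which the other curve crosses $O(n+n')$ times along flow lines. Each such flow line winds a bounded amount around the short, almost straight arcs involved. So the linking number changes by $O(n+n')$. We obtain two closed braids that follow the orbits of points $z,z'\in\Ann$ for $n$ and $n'$ steps, and are closed by short linear motions. These motions contribute $O(n+n')$ to~$\cro$. Setting $X=\sum_{i<n}\big(x(P^{i+1}z)-x(P^iz)\big)$ and defining $X'$ similarly, Lemma~\ref{L:Formula} gives
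\begin{equation}\label{E:Asym}
2\,\Lk\big(k(y,T),k(y',T')\big)=\sum_{i<n,\ j<n'}\bar\kappa(P^iz,P^jz')+X(n'-X')+X'(n-X)+O(n+n').
\end{equation}
We have $\bar\kappa\ge-\one[\bar\kappa<0]$. By the Dunford--Zygmund theorem~\cite{Du,Zy}, the averages of a bounded measurable function over the pairs $(P^iz,P^jz')$, with $i<n$ and $j<n'$, converge almost everywhere to its integral when $n$ and $n'$ tend to infinity independently. Hence, for almost every pair,
\[
\liminf\frac{2\,\Lk\big(k(y,T),k(y',T')\big)}{nn'}\ge A(1-A')+A'(1-A)-(\mu\times\mu')(\bar\kappa<0),
\]
and the right-hand side is positive by Proposition~\ref{P:Annulus}. This is the result, since $n/T$ and $n'/T'$ are bounded away from zero.

If a measure is carried by $c_+$ or~$c_-$, the result follows from the last three formulas of Lemma~\ref{L:Formula}, because $X$ and $n-X$ are both at least $\eps n$ along an arc of orbit.
\end{proof}

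\subsection{Self-linking of periodic orbits}

\begin{prop}\label{P:Self}
The flow on~$M$ satisfies condition~$(b)$ of Definition~\ref{D:Left}.
\end{prop}

\begin{proof}
For a periodic orbit~$\beta$, let $\rho$ be its rotation number in a Seifert framing, with the sign convention of~$\Lk$. It is the limit of $\Lk(\beta,\beta_N)/N$, where the curve $\beta_N$ follows the linearized flow for $N$ periods very close to~$\beta$, and is closed by a short arc.

For $\beta=c_\pm$ we can take for $\beta_N$ a true arc of orbit, closed by a short arc. It makes at least a fixed positive multiple of~$N$ returns, and each of them contributes at least $\eps$ to $\Lk(c_\pm,\beta_N)$, up to a bounded total error. So $\rho>0$.

Otherwise $\beta$ has some class $(n,X)$ and meets $\Ann$ in points $z_i=P^iz_0$, $i\in\Z/n\Z$. After a shear, their abscissae are distinct. Let $\mathcal N$ be the number of ordered pairs $i\ne j$ such that $I(z_i)$ and $I(z_j)$ are nested. By~\eqref{E:Kappa}, pairs of strands with different indices contribute at least $-N\mathcal N$ to $\cro(\beta,\beta_N)$. Pairs of neighbouring strands contribute the total rotation of a tangent vector during $Nn$ steps, divided by~$\pi$, up to a bounded error. So Lemma~\ref{L:Formula} gives
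\[
2\rho\ge-\mathcal N-n\Big(1-\frac\eta\pi\Big)+2X(n-X).
\]
Now apply Lemma~\ref{L:Arcs} to the periodic walks $x_i=x(z_i)$, $i\in\Z/n\Z$, and $x'_j=x(z_j)+(-1)^j\epsilon$, $j\in\Z/2n\Z$, with $\epsilon$ small. Both have speed $X/n$. Among the $2n^2$ pairs of arcs, the $2n$ pairs with $i\equiv j\bmod n$ are nested, and so are $2\mathcal N$ others. We get $\mathcal N+n\le2X(n-X)$. Therefore $2\rho\ge n\eta/\pi>0$.
\end{proof}

\begin{proof}[Proof of Theorems~A and~B]
The sphere $M$ is a finite cover of~$\un\Sigma$, say of degree~$d$. Propositions~\ref{P:Measures} and~\ref{P:Self} prove~$(i)$.

For $(ii)$, the linking number of two links in $\un\Sigma$ is $1/d$ times that of their preimages~\cite[Lemma~2.2]{D15}. The preimage of a curve $k(y,T)$ consists of $d$ arcs of orbits joined by short segments. For almost every pair $(y,y')$, every pair of lifts is typical for a pair of ergodic measures on~$M$. The derivation of~\eqref{E:Asym} applies to such unions of arcs, and gives the sum of the $d^2$ corresponding expressions. Each of them has a positive lower limit after division by~$TT'$, whence~$(a)$.

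Finally, let $\beta$ be one component of the preimage of a periodic orbit. The rotation number of this orbit is a positive multiple of the sum of the rotation number of~$\beta$ and of the linking numbers of~$\beta$ with the other components. All these terms have the required sign, whence~$(b)$.
\end{proof}

\section{Sharpness and further questions}\label{S:Further}

\subsection{Below one quarter}

\begin{proof}[Proof of Proposition~\ref{P:Sharp}]
We may assume $\delta>0$. Let $k$ be a smooth even function with $\delta\le k\le1$, $k(0)=\delta$, and $k(s)=1$ for $|s|\ge\epsilon$. Let $f$ solve $f''+kf=0$ with $f(0)=1$ and $f'(0)=0$. Let $s_0$ be its first positive zero, and $\lambda=|f'(s_0)|$. The metric $ds^2+\lambda^{-2}f(s)^2du^2$ on $[-s_0,s_0]\times\R/2\pi\Z$ defines a smooth sphere with curvature~$k$. Its equator $c$ has length $L_c=2\pi/\lambda$, which tends to~$2\pi$ as $\epsilon\to0$. So $L_c<\pi/\sqrt\delta$ for small~$\epsilon$.

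The construction of~$P$ and Lemma~\ref{L:Formula} use only the positivity of the curvature. Near~$c_+$, one return has length close to $2\pi/\sqrt\delta>2L_c$, so the displacement of~$P$ is larger than~$1$. Hence $n-X$ decreases linearly along the orbits near~$c_+$, and condition~$(b)$ fails for~$c_+$ in~$\Sph^3$. As the preimage of $c_+$ is connected, it also fails in~$\un\Sph^2$.
\end{proof}

\begin{remark}\label{R:End}
The limit $\delta=1/4$ cannot be reached by such examples. On a positively curved sphere of revolution, let $r$ be the radius of the parallels and $r_0$ that of the equator. Integrating $r''=-Kr$ from a pole to the equator gives $\int_0^{r_0}2Kr\,dr=1$. If $K\le1$ everywhere and $K=1/4$ on the equator, then $r_0>1$. So the equator is strictly longer than the distance~$2\pi$ between consecutive conjugate points. In particular, a neighbourhood of the equator of the ellipsoid with axes $(1,1,2)$, which is the piece used in~\cite{DR} for $\delta=1/4$, does not extend to a smooth sphere of revolution with $1/4\le K\le1$.
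\end{remark}

\subsection{Two questions}

Harris and Paternain~\cite{HP} proved that a Finsler sphere of reversibility~$r$ has a dynamically convex geodesic flow when its flag curvature is pinched by more than $(r/(r+1))^2$. Sections~\ref{S:Arcs}, \ref{S:Annulus} and~\ref{S:Link} need only an admissible return map, but Lemma~\ref{L:Advance} and formula~\eqref{E:Jacobi} are Riemannian.

\begin{ques}
Does the condition of Harris and Paternain imply left-handedness?
\end{ques}

Theorem~A is sharp for the sphere. For a sphere with two cone points of different orders, the example above is not available.

\begin{ques}
Given coprime $p\ne q$, what is the smallest pinching that forces left-handedness on the sphere with cone points of orders $p$ and~$q$?
\end{ques}

\end{document}
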